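# The best rational approximation of |x| in closed form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly, in every degree, the error of best uniform rational approximation to $|x|$ on $[-1,1]$. For even $n$ it equals $2\kappa\sqrt{1-\kappa^2}$, where $\kappa$ is the singular modulus with $K'(\kappa)/K(\kappa)=\sqrt{4n+3}$. The best previous result was Stahl's asymptotic formula $(8+o(1))e^{-\pi\sqrt n}$. More generally, we find the error and the extremal function for rational approximation of $\sqrt t$, in absolute error, on any compact interval in $[0,\infty)$.

## 1. Introduction

### Previous results

A real rational function has *type* $(m,n)$ if its numerator and denominator have degrees at most $m$ and $n$. Put
$$E_{m,n}=\min_{r\text{ of type }(m,n)}\ \max_{-1\le x\le1}\bigl|\,r(x)-|x|\,\bigr| .$$
Finding $E_{n,n}$ has been a model problem of rational approximation since 1964.

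- Newman [N] proved $\frac12e^{-9\sqrt n}\le E_{n,n}\le3e^{-\sqrt n}$ for $n\ge4$.
- Bulanov [B] and Vyacheslavov [Vy] showed that the exact order is $e^{-\pi\sqrt n}$.
- Varga, Ruttan and Carpenter [VRC] computed $E_{n,n}$ for $n\le80$ in high precision. They conjectured that $e^{\pi\sqrt{2n}}E_{2n,2n}$ tends to $8$, and further that it has an asymptotic series in powers of $n^{-1/2}$.
- Stahl proved $E_{n,n}=(8+o(1))e^{-\pi\sqrt n}$ in [S1], and its analogue for $|x|^\alpha$ in [S2].

To my knowledge, no further term of the asymptotics has been proved, and no formula for $E_{n,n}$ or for the best approximant has been given.

The problem is equivalent to approximating $\sqrt t$ on $[0,1]$. Zolotarev solved the corresponding problem for *relative* error, on intervals not containing $0$, in 1877 (see [A]). His solution does not apply to absolute error.

### New results

Let
$$K(k)=\int_0^{\pi/2}\frac{d\psi}{\sqrt{1-k^2\sin^2\psi}},\qquad K'(k)=\int_0^{\pi/2}\frac{d\psi}{\sqrt{\cos^2\psi+k^2\sin^2\psi}} .$$
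Both functions are holomorphic in the half-disc $|k|<1$, $\operatorname{Re}k>0$. For purely imaginary $k\ne0$ we take limits from inside the half-disc.

**Theorem 1.** *Let $n\ge0$ be even and $D=4n+3$. Define $\kappa\in(0,1)$ by $K'(\kappa)/K(\kappa)=\sqrt D$, and put $q=e^{-\pi\sqrt D}$. Then*
$$E_{n,n}=E_{n+1,n+1}=2\kappa\sqrt{1-\kappa^2}=8\,q^{1/2}\prod_{j\ge1}(1+q^{2j-1})^{-12}.\tag{1}$$
*The last two expressions, with $D=4n+7$, give $E_{n+2,n}$.*

In classical notation the error is $G_D^{-12}=8w^{-12}$, where $G_D$ is Ramanujan's class invariant and $w=\mathfrak f(\sqrt{-D})$ is Weber's. By the theory of complex multiplication, it is expressible in radicals. Weber's tables [W] give these examples.

| type | $D$ | $w$ is the positive root of | error |
|---|---|---|---|
| $(0,0)$ | 3 | $w^3-2$ | $1/2$ |
| $(2,0)$ | 7 | $w^2-2$ | $1/8$ |
| $(2,2)$ | 11 | $w^3-2w^2+2w-2$ | $4.36890\cdot10^{-2}$ |
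| $(4,4)$ | 19 | $w^3-2w-2$ | $8.50148\cdot10^{-3}$ |
| $(40,40)$ | 163 | $w^3-6w^2+4w-2$ | $1.56133\cdot10^{-8}$ |

The first two rows are the errors of the familiar best approximants $\frac12$ and $x^2+\frac18$.

The next corollary contains Stahl's theorem for $|x|$. It also proves the conjectured asymptotic series and identifies all its coefficients.

**Corollary.** *For every even $n\ge0$,*
$$1-13\,e^{-2\pi\sqrt{n+3/4}}<\frac{E_{n,n}}{8\,e^{-\pi\sqrt{n+3/4}}}<1 .$$
*Consequently $e^{\pi\sqrt{2n}}E_{2n,2n}\sim\sum_{j\ge0}c_jn^{-j/2}$ as $n\to\infty$, where*
$$\sum_{j\ge0}c_ju^j=8\exp\Bigl(-\pi\sqrt2\,\frac{\sqrt{1+3u^2/8}-1}{u}\Bigr)=8-\frac{3\pi}{\sqrt2}\,u+\frac{9\pi^2}{32}\,u^2+\cdots .$$

Theorem 1 is a special case of a result for general intervals. Fix $0\le a<b$ and an integer $N\ge1$. Let $R$ be the best uniform approximant to $\sqrt t$ on $[a^2,b^2]$ of type
$$(m_1,m_2)=\bigl(\lfloor N/2\rfloor,\ \lfloor (N-1)/2\rfloor\bigr),$$
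and let $E$ be its error. As $N$ varies, this covers all types $(m,m)$ and $(m+1,m)$.

**Theorem 2.** *The error $E$ is the unique number in $(0,b)$ such that*
$$K'(k)K'(\ell)=4N\,K(k)K(\ell),\qquad\text{where}\quad k,\ell=\frac{a\pm\sqrt{a^2-E^2}}{b+\sqrt{b^2-E^2}} .\tag{2}$$
*When $a<E$, the moduli $k$ and $\ell$ are complex conjugates.*

To describe $R$, put $\Delta(t)=(t-a^2)(b^2-t)$ and
$$U(t)=\int_0^{\pi/2}\frac{d\psi}{\sqrt{t-E^2\sin^2\psi}}\quad(t>E^2),\qquad V(t)=\int_0^{\pi/2}\frac{d\psi}{\sqrt{E^2-t\sin^2\psi}}\quad(t\le0).$$

**Theorem 3.** *For $a<x<b$,*
$$R(x^2)=(x+E)\operatorname{dn}\Bigl((x+E)Z(x),\ \frac{2\sqrt{xE}}{x+E}\Bigr),\tag{3}$$
*where the second argument of the Jacobi function is the modulus, and*
$$Z(x)=\frac{\sqrt{\Delta(x^2)}}{\pi}\left[N\int_{b^2}^\infty\frac{U(t)\,dt}{(t-x^2)\sqrt{|\Delta(t)|}}+\frac12\int_{-\infty}^0\frac{V(t)\,dt}{(x^2-t)\sqrt{|\Delta(t)|}}\right].\tag{4}$$

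### Method

The method has a parallel in Liu's analysis of Gauss quadrature [L]. Liu continues a function such as $|x|$ to the plane cut along the vertical line through its singularity. The contour integral for the remainder is then collapsed onto that cut, where only the jump of the function enters, multiplied by a kernel that is known asymptotically.

In best approximation the kernel depends on unknown nodes. The new step is to replace the error by an elliptic integral $Z$ of the error. This integral is chosen so that its real part on the cut depends only on $E$ and on the jump of $|x|$. Collapsing the contour then gives an exact identity.

We also use two older devices. Writing the error as $E\cos\varphi$ goes back to Chebyshev and Akhiezer, and is applied to related problems in [EY, NPVY]. Formula (6) below is the form of Newman's approximants.

Apart from standard formulas for elliptic and Legendre functions [DLMF, Chs. 14, 19, 22], the proofs use only the following classical result [A, Ch. II].

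**Alternation theorem.** A continuous real function on a compact interval has a unique best approximant of type $(m_1,m_2)$. Suppose it is $p_1/p_2\not\equiv0$ in lowest terms, and let $d=\min(m_1-\deg p_1,\ m_2-\deg p_2)$. Then the error attains its maximal modulus, with alternating signs, at $m_1+m_2+2-d$ or more points.

## 2. The structure of the best approximant

Put
$$r(x)=R(x^2),\qquad f(x)=r(x)-x .$$
Since $r$ is even, $E>0$. Comparison with the constant $(a+b)/2$ gives $E<b$, so $R\not\equiv0$.

**Lemma 1.**

(i) *The complex zeros of $f^2-E^2$ are points $a=x_0<x_1<\dots<x_N=b$. The two endpoints are simple zeros, the others are double, and $f(x_j)=(-1)^jE$.*

(ii) *$f^{-1}([-E,E])=[a,b]$, $f(\infty)=\infty$, and $f'\neq0$ on each interval $(x_{j-1},x_j)$.*

(iii) *$\operatorname{Re}(r(x)/x)>0$ for $\operatorname{Re}x>0$, and*
$$R(t)=A_0+A_\infty t+\sum_j\frac{A_jt}{t+y_j^2},\qquad A_0\ge E,\quad A_\infty\ge0,\quad A_j,y_j>0.\tag{5}$$

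*Proof.* Write $R=p_1/p_2$ in lowest terms, with $d$ as above. Note that $m_1+m_2=N-1$ and $\max(2m_1,2m_2+1)=N$. The numerator $p_1(x^2)-xp_2(x^2)$ of $f$ has degree
$$\nu=\max(2\deg p_1,\ 2\deg p_2+1)\le N-2d.$$
This exceeds the degree of the denominator. Hence $f(\infty)=\infty$, and $f^2-E^2$ has at most $2N-4d$ zeros.

There are at least $N+1-d$ alternation points in $[a,b]$, and each interior one is a multiple zero of $f^2-E^2$. This gives at least $2N-2d$ zeros. Therefore $d=0$, $\nu=N$, and all these counts are equalities. This proves (i), except for the sign of $f(a)$.

For $-E<c<E$, the function $f-c$ vanishes in each of the $N$ intervals $(x_{j-1},x_j)$. Since $\nu=N$, these zeros are simple and there are no others. This proves (ii).

Let $\xi_1,\dots,\xi_N>0$ be the zeros of $f$. Then $p_1(x^2)\mp xp_2(x^2)=C\prod_j(\xi_j\mp x)$ for a constant $C$, so
$$\frac{r(x)}x=\frac{1+B(x)}{1-B(x)},\qquad B(x)=\prod_{j=1}^N\frac{\xi_j-x}{\xi_j+x}.\tag{6}$$
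Thus the odd function $r(x)/x$ has positive real part in the right half-plane and negative real part in the left. Its poles, including a possible pole at $\infty$, must therefore lie on the imaginary axis and be simple, with positive leading coefficients.

Partial fractions now give the form (5). Here $A_0>0$, because $B(0)=1$. So $f(0)=A_0>0$. Since $f$ has no zero or pole on $[0,a]$, it follows that $f(a)=E$. By (ii), $f>E$ on $[0,a)$. Hence $A_0\ge E$. ∎

Let $\Pi$ be the open first quadrant, and let $X$ be its closure with the poles $iy_j$ removed. By (5),
$$\operatorname{Im}r\ge0\ \text{ on }X,\qquad r\ge E\ \text{ on }[0,\infty).\tag{7}$$

**The phase.** Let $\varphi$ be the continuous increasing function on $[a,b]$ with
$$f=E\cos\varphi,\qquad\varphi(x_j)=j\pi .$$
By Lemma 1, $\varphi$ is analytic on $(a,b)$ and $\varphi'>0$ there. This includes the points $x_j$, because the zeros there are exactly double.

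Since $f$ omits $\pm E$ and $\infty$ on $X\setminus[a,b]$, the function $\varphi$ continues holomorphically to $\Pi$. The continuation is continuous on $X$, and analytic at every point of $X$ except $a$ and $b$.

Write $\varphi=u+iv$. By Lemma 1(ii), $v\ne0$ off $[a,b]$. Since $\varphi'>0$ on $(a,b)$, we get $v>0$ on $X\setminus[a,b]$. On $(0,a)$ and $(b,\infty)$, $\cos\varphi$ is real and of modulus greater than $1$. So by continuity,
$$u=0\ \text{ on }(0,a),\qquad u=N\pi\ \text{ on }(b,\infty).\tag{8}$$

The number $e^{i\varphi}$ is the root of smaller modulus of $\omega+\omega^{-1}=2f/E$. It is therefore analytic, with a zero, at each pole of $f$. Hence, in $X$,
$$\varphi(x)=O\bigl(\log|x-iy_j|^{-1}\bigr)\ \ (x\to iy_j),\qquad\varphi(x)=O(\log|x|)\ \ (x\to\infty).\tag{9}$$

## 3. An elliptic integral of the error

Let $g(z)=(z^2-E^2)^{-1/2}$ be the branch on $\mathbb C\setminus[-E,E]$ with $g(z)\sim1/z$ at infinity. For $x\in X\setminus\{0\}$, let $\Gamma_x$ be the path that runs horizontally from $0$ to $u$ and then vertically to $\varphi(x)=u+iv$. Define
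$$Z(x)=\int_{\Gamma_x}g(z)\,ds,\qquad z=2x+E\cos s.\tag{10}$$
We show in Section 4 that this function is given by (4).

**Lemma 2.** *$Z$ is well defined and continuous on $X\setminus\{0\}$, and holomorphic in $\Pi$. For real $x>0$ we have $z>E$ on $\Gamma_x$. Moreover,*
$$Z(x)=\begin{cases}O(\log|x-iy_j|^{-1}),&x\to iy_j,\\ O(|x|^{-1}\log|x|),&x\to\infty,\\ O(|x|^{-1/2}),&x\to0.\end{cases}$$

*Proof.* For $v>0$ and $0\le\tau\le v$ we have
$$\cos(u+i\tau)=\alpha\cos(u+iv)+\beta\cos u,\qquad\alpha=\frac{\sinh\tau}{\sinh v},\quad\beta=\frac{\sinh(v-\tau)}{\sinh v}.$$
Here $\alpha,\beta\in[0,1]$. So on the vertical part of $\Gamma_x$,
$$z=(2-\alpha)x+\alpha r(x)+\beta E\cos u .$$
Using $\operatorname{Im}r\ge0$ and $\operatorname{Re}(r/x)\ge0$, we obtain
$$\operatorname{Im}z\ge\operatorname{Im}x,\qquad|z|\ge|x|-E.\tag{11}$$
These inequalities plainly hold on the horizontal part too.

Now let $x>0$ be real. There are three cases.

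- If $x\le a$, then $z\ge2x+E$ by (8).
- If $a\le x\le x_1$, then $z\ge2x+f(x)=x+r(x)>E$ by (7). At $x=x_1$ this says $2x_1-E>E$, so $x_1>E$.
- If $x\ge x_1$, then $z\ge2x-E>E$ on the horizontal part. A vertical part occurs only for $x>b$. There $z$ is real and moves monotonically from $2x\pm E>E$ to $x+r(x)>E$.

Thus $z$ avoids $[-E,E]$ on $\Gamma_x$ for every $x\in X\setminus\{0\}$, and $Z$ is well defined. For $x'$ near $x$, Cauchy's theorem lets us replace $\Gamma_{x'}$ by the fixed path $\Gamma_x$ followed by the segment $[\varphi(x),\varphi(x')]$. This proves continuity and holomorphy.

The bounds at $iy_j$ and at $\infty$ follow from (9) and (11).

As $x\to0$, we have $Eu^2/2\le(1+o(1))|x|$. Indeed, if $a>0$, then $u=O(|x|)$. If $a=0$, then $f(x)=E-x+O(x^2)$, so $E\varphi^2/2\sim x$. Hence on $\Gamma_x$,
$$\operatorname{Re}z-E\ge2\operatorname{Re}x-(1+o(1))|x| .$$
Either $\operatorname{Im}x\ge|x|/2$ or $2\operatorname{Re}x\ge\sqrt3\,|x|$. Together with (11), this gives $|z-E|\ge|x|/2$ and $|z+E|\ge E$ for small $x$. The length of $\Gamma_x$ stays bounded, so the last estimate follows. ∎

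The next lemma is the main step. On every part of the boundary, one real component of $Z$ is known without knowing $r$.

**Lemma 3.**

(i) *$\operatorname{Re}Z=0$ on $(0,a)$, and $\operatorname{Im}Z=0$ on $(a,b)$.*

(ii) *$\operatorname{Re}Z(x)=N\,U(x^2)$ for $x>b$.*

(iii) *$\operatorname{Re}Z(iy)=\frac12V(-y^2)$ for $y>0$, $y\ne y_j$.*

*Proof.* For real $x>0$, the factor $g(z)$ in (10) is real. So the horizontal part of $\Gamma_x$ gives $\operatorname{Re}Z$, and the vertical part gives $i\operatorname{Im}Z$. With (8), this proves (i).

For $x>b$ it gives $\operatorname{Re}Z=N\int_0^\pi g(z)\,ds$. Put $s=2\theta$, so that
$$z^2-E^2=4(x-E\sin^2\theta)(x+E\cos^2\theta).$$
The substitutions $\tan\theta=\tau=\sqrt{(x+E)/x}\,\tan\psi$ yield
$$\int_0^\pi g(z)\,ds=\int_0^\infty\frac{d\tau}{\sqrt{(x+(x-E)\tau^2)(x+E+x\tau^2)}}=\int_0^{\pi/2}\frac{d\psi}{\sqrt{x^2-E^2\sin^2\psi}} .$$
This proves (ii).

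For (iii), fix $x=iy$ and let
$$\Omega=\{s:\ \operatorname{Im}s\ge0,\ \operatorname{Im}(2iy+E\cos s)>0\}.$$
This set contains the real axis. With each of its points it also contains the vertical segment down to the real axis, so it is simply connected. Let $G$ be the primitive of $g(2iy+E\cos s)$ on $\Omega$ with $G(0)=0$. By (11), $Z(iy)=G(\varphi(iy))$.

*Reduction to one half-strip.* We have $G(s+2\pi)-G(s)=2\int_0^\pi g(z)\,ds$. This number is purely imaginary: for real $s$, the map $s\mapsto\pi-s$ sends $z$ to $-\bar z$, and $g(-\bar z)=-\overline{g(z)}$. Thus $\operatorname{Re}G$ has period $2\pi$.

Since $r(iy)$ is real, $\operatorname{Im}f(iy)=-y$. This is where the jump of $|x|$ across the cut enters. It says that $E\sin u\sinh v=y>0$. After a translation by a multiple of $2\pi$, we may therefore assume $0<u<\pi$.

*Change of variable.* The map $\rho=iy+E\cos s$ sends $\Omega\cap\{0<\operatorname{Re}s<\pi,\ \operatorname{Im}s>0\}$ conformally onto the strip $|\operatorname{Im}\rho|<y$. It sends the boundary point $0$ to $E+iy$, and $u+iv$ to the real number $r(iy)$. Hence
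$$\operatorname{Re}Z(iy)=\operatorname{Re}\int_{r(iy)}^{E+iy}\frac{d\rho}{W},\qquad W=\frac{E\sin s}{g(\rho+iy)},$$
along any path in the strip, where
$$W^2=\bigl(E^2-(\rho-iy)^2\bigr)\bigl((\rho+iy)^2-E^2\bigr).$$
Write $E+iy=ce^{i\theta_0}$ with $c>0$ and $0<\theta_0<\pi/2$. We integrate along the real axis from $r(iy)$ to $c$, and then along the arc $\rho=ce^{i\theta}$, $0\le\theta\le\theta_0$.

*The real segment.* For real $\rho$ put $S=1/g(\rho+iy)$. Then $\operatorname{Im}S>0$ and $(E\sin s)^2=-\bar S^2$. Since $\operatorname{Re}\sin s>0$, we get $E\sin s=i\bar S$ and $W=i|S|^2$. So the real segment contributes nothing to the real part, and the unknown value $r(iy)$ drops out.

*The arc.* Here
$$W^2=-(\rho^4-2c^2\rho^2\cos2\theta_0+c^4)=-4c^2\rho^2(\sin^2\theta_0-\sin^2\theta).$$
The value at $\theta=0$ fixes the sign of the root, so $W=2ic\rho\sqrt{\sin^2\theta_0-\sin^2\theta}$. Therefore
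$$\operatorname{Re}Z(iy)=\frac1{2c}\int_0^{\theta_0}\frac{d\theta}{\sqrt{\sin^2\theta_0-\sin^2\theta}}=\frac{K(y/c)}{2c}=\frac12\int_0^{\pi/2}\frac{d\psi}{\sqrt{E^2+y^2\cos^2\psi}} .$$
This equals $\frac12V(-y^2)$. ∎

## 4. The contour integral

Define
$$I=\int_{b^2}^\infty\frac{U(t)\,dt}{\sqrt{|\Delta(t)|}},\qquad J=\int_{-\infty}^0\frac{V(t)\,dt}{\sqrt{|\Delta(t)|}} .$$

**Proposition 4.** *We have $J=2NI$. The function (10) satisfies (4) on $(a,b)$.*

*Proof.* In the upper half-plane, take the branch of $\sqrt{\Delta(t)}$ that is positive on $(a^2,b^2)$. Its boundary values are $i\sqrt{|\Delta|}$ for $t<a^2$ and $-i\sqrt{|\Delta|}$ for $t>b^2$. Put
$$\Phi(t)=Z(\sqrt t)/\sqrt{\Delta(t)} .$$

By Lemma 2, $\Phi$ is holomorphic in the upper half-plane and is $O(|t|^{-3/2}\log|t|)$ at infinity. It is continuous up to $\mathbb R$ except at finitely many points $t_0$, where it is $O(|t-t_0|^{-3/4})$. By Lemma 3, away from those points,
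$$\sqrt{|\Delta(t)|}\ \operatorname{Im}\Phi(t)=\begin{cases}-\frac12V(t),&t<0,\\0,&0<t<b^2,\\N\,U(t),&t>b^2.\end{cases}$$

The bounds allow us to collapse a large semicircular contour onto $\mathbb R$. Cauchy's theorem gives $\int_{\mathbb R}\Phi(t)\,dt=0$. The imaginary part of this identity is $NI-J/2=0$.

In the same way, for $\operatorname{Im}\zeta>0$,
$$\int_{\mathbb R}\frac{\Phi(t)\,dt}{t-\zeta}=2\pi i\,\Phi(\zeta),\qquad\int_{\mathbb R}\frac{\Phi(t)\,dt}{t-\bar\zeta}=0 .$$
Subtracting the conjugate of the second identity from the first gives
$$\Phi(\zeta)=\frac1\pi\int_{\mathbb R}\frac{\operatorname{Im}\Phi(t)}{t-\zeta}\,dt .$$
Letting $\zeta\to x^2\in(a^2,b^2)$ gives (4). ∎

**Proof of Theorem 3.** Fix $x\in(a,b)$. For $0\le s\le\varphi(x)$ put
$$\zeta=\int_0^sg(2x+E\cos\sigma)\,d\sigma,\qquad\rho=x+E\cos s .$$
The integrand is positive by Lemma 2. So $\rho$ is a nonconstant analytic function of $\zeta\in[0,Z(x)]$, with $\rho(0)=x+E$ and
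$$\Bigl(\frac{d\rho}{d\zeta}\Bigr)^2=\bigl(E^2-(\rho-x)^2\bigr)\bigl((\rho+x)^2-E^2\bigr)=\bigl((x+E)^2-\rho^2\bigr)\bigl(\rho^2-(x-E)^2\bigr).$$
Such a function is unique, since differentiation gives a second-order equation with initial data $\rho(0)=x+E$, $\rho'(0)=0$.

For modulus $\mu$, the Jacobi function satisfies $(\operatorname{dn}')^2=(1-\operatorname{dn}^2)(\operatorname{dn}^2-1+\mu^2)$. Hence $\rho=(x+E)\operatorname{dn}((x+E)\zeta,\mu)$ with $\mu=2\sqrt{xE}/(x+E)$. At $\zeta=Z(x)$ we have $\rho=r(x)$, which is (3). Formula (4) is in Proposition 4. ∎

## 5. Evaluation of the two integrals

Let $P=P_{-1/2}$ and $Q=Q_{-1/2}$ be the Legendre functions on $(1,\infty)$. They form a basis of solutions of
$$L_zy:=\bigl((z^2-1)y'\bigr)'+\tfrac14y=0,$$
with $P(1)=1$ and $Q$ unbounded at $1$. We use the standard formulas
$$P(z)=\frac2\pi\int_0^{\pi/2}\frac{d\psi}{\sqrt{1+\frac{z-1}2\sin^2\psi}},\qquad Q(z)=\int_0^{\pi/2}\frac{d\psi}{\sqrt{\frac{z+1}2-\sin^2\psi}},\tag{12}$$
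their Landen transforms
$$P(\cosh\xi)=\frac2\pi e^{-\xi/2}K'(e^{-\xi}),\qquad Q(\cosh\xi)=2e^{-\xi/2}K(e^{-\xi}),\tag{13}$$
and Heine's integral
$$Q(\cosh\eta)=\int_0^\infty(\cosh\eta+\sinh\eta\cosh\theta)^{-1/2}\,d\theta.$$
By (13), as $\xi\to\infty$ we have $P(\cosh\xi)\sim\frac2\pi\xi e^{-\xi/2}$ and $Q(\cosh\xi)\sim\pi e^{-\xi/2}$.

The next two product formulas are classical; for the first, see Durand [D]. We include proofs for completeness.

**Lemma 5.** *Let $\xi,\eta>0$ and $z_\pm=\cosh(\xi\pm\eta)$. Then*
$$\int_{z_+}^\infty\frac{Q(z)\,dz}{\sqrt{(z-z_+)(z-z_-)}}=Q(\cosh\xi)\,Q(\cosh\eta),\tag{14}$$
$$\int_1^\infty\frac{P(z)\,dz}{\sqrt{(z+z_+)(z+z_-)}}=\pi P(\cosh\xi)\,P(\cosh\eta).\tag{15}$$

*Proof.* Put $z=\cosh\xi\cosh\eta+\sinh\xi\sinh\eta\cosh\theta$. The left side of (14) becomes $\int_0^\infty Q(z)\,d\theta$. Direct differentiation gives
$$z_\xi^2-\frac{z_\theta^2}{\sinh^2\xi}=z^2-1,\qquad z_{\xi\xi}+z_\xi\coth\xi-\frac{z_{\theta\theta}}{\sinh^2\xi}=2z .$$
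Since $L_zQ=0$, it follows that
$$\bigl(\partial_\xi^2+\coth\xi\,\partial_\xi+\tfrac14\bigr)Q(z)=\frac{\partial_\theta^2Q(z)}{\sinh^2\xi}.$$
All terms are $O(e^{-\theta/2})$, locally uniformly in $\xi$. The right side integrates to zero over $\theta>0$. So the left side of (14) solves the Legendre equation in the variable $\cosh\xi$.

By Heine's integral, this solution is asymptotic to $\pi e^{-\xi/2}Q(\cosh\eta)$ as $\xi\to\infty$. The asymptotics of $P$ and $Q$ identify it as the right side of (14).

For (15), put $z_1=\cosh\xi$ and $z_2=\cosh\eta$. Then
$$H:=(z+z_+)(z+z_-)=z^2+z_1^2+z_2^2+2zz_1z_2-1$$
is symmetric in $z,z_1,z_2$. Using $(z+z_1z_2)^2=H+(z_1^2-1)(z_2^2-1)$, we compute
$$L_zH^{-1/2}=\tfrac14H^{-1/2}-2(1+zz_1z_2)H^{-3/2}+3(z^2-1)(z_1^2-1)(z_2^2-1)H^{-5/2}.$$
This is also symmetric, so $L_{z_1}H^{-1/2}=L_zH^{-1/2}$.

Let $Y(z_1,z_2)$ be the left side of (15). Two integrations by parts give $L_{z_1}Y=0$. The boundary terms vanish at $z=1$ because of the factor $z^2-1$, and they are $O(z^{-1/2}\log z)$ at infinity.

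The function $Y$ is symmetric and continuous for $z_1,z_2\ge1$. Since $Q$ is unbounded at $1$, it follows that $Y=Y(1,1)P(z_1)P(z_2)$. Finally, insert (12) and substitute $\omega^2=1+\frac{z-1}2\sin^2\psi$:
$$Y(1,1)=\int_1^\infty\frac{P(z)\,dz}{z+1}=\frac2\pi\int_0^{\pi/2}\!\!\int_1^\infty\frac{2\,d\omega\,d\psi}{\omega^2-\cos^2\psi}=\int_1^\infty\frac{2\,d\omega}{\omega\sqrt{\omega^2-1}}=\pi .\qquad∎$$

**Proposition 6.** *Regard $a,b,E$ as independent parameters with $0\le a<b$ and $0<E<b$. Put $\Lambda=b+\sqrt{b^2-E^2}$ and define $k,\ell$ as in (2). Then*
$$I=\frac4\Lambda K(k)K(\ell),\qquad J=\frac2\Lambda K'(k)K'(\ell).\tag{16}$$

*Proof.* We have
$$k+\ell=2a/\Lambda,\qquad k\ell=E^2/\Lambda^2,\qquad1+k\ell=2b/\Lambda .$$
First suppose $E<a<b$. Then $k=e^{-\xi}$ and $\ell=e^{-\eta}$ with $\xi,\eta>0$, and
$$2b^2/E^2-1=\cosh(\xi+\eta),\qquad2a^2/E^2-1=\cosh(\xi-\eta).$$
By (12),
$$U(t)=\frac1EQ\Bigl(\frac{2t}{E^2}-1\Bigr),\qquad V(t)=\frac\pi{2E}P\Bigl(1-\frac{2t}{E^2}\Bigr).$$
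Lemma 5 therefore gives
$$I=\frac1EQ(\cosh\xi)Q(\cosh\eta),\qquad J=\frac{\pi^2}{2E}P(\cosh\xi)P(\cosh\eta).$$
Now (13) and $\sqrt{k\ell}=E/\Lambda$ give (16).

Next fix $b$ and $E$, and let $a$ vary in $(0,b)$. The integrals $I$ and $J$ are real-analytic in $a$. The moduli $k,\ell$ stay in the half-disc where $K$ and $K'$ are holomorphic. The right sides of (16) are symmetric in $k,\ell$, so they are holomorphic functions of $k+\ell$ and $k\ell$. They are thus also real-analytic in $a$, including at $a=E$.

Hence (16) holds for $0<a<b$. The case $a=0$ follows by dominated convergence. ∎

## 6. Proofs of the error formulas

**Proof of Theorem 2.** By Proposition 6, equation (2) is equivalent to $J=2NI$. The true error satisfies this by Proposition 4. As functions of $E\in(0,b)$, $I$ is strictly increasing and $J$ is strictly decreasing, by the definitions of $U$ and $V$. So the solution is unique. ∎

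**Proof of Theorem 1.** By uniqueness, a best approximant to $|x|$ on $[-1,1]$ is even, and hence is a rational function of $x^2$. For even $n$, the types $(n,n)$ and $(n+1,n+1)$ therefore both correspond to $a=0$, $b=1$, $N=n+1$. The type $(n+2,n)$ corresponds to $N=n+2$. In each case $D=4N-1$.

Write $E=2\kappa\kappa'$ with $0<\kappa<1/\sqrt2$ and $\kappa'=\sqrt{1-\kappa^2}$. Then $\Lambda=2\kappa'^2$, so $k,\ell=\pm i\kappa/\kappa'$. The imaginary-modulus and reciprocal-modulus transformations [DLMF, §19.7(i)] give
$$K(\pm i\kappa/\kappa')=\kappa'K(\kappa),\qquad K'(\pm i\kappa/\kappa')=\kappa'\bigl(K'(\kappa)\mp iK(\kappa)\bigr).$$
Equation (2) becomes
$$K'(\kappa)^2+K(\kappa)^2=4N\,K(\kappa)^2,$$
that is, $K'(\kappa)/K(\kappa)=\sqrt{4N-1}$.

The product in (1) is Jacobi's identity $\kappa\kappa'=4q^{1/2}\prod_{j\ge1}(1+q^{2j-1})^{-12}$ for the nome $q=e^{-\pi K'(\kappa)/K(\kappa)}$. ∎

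**Proof of the Corollary.** Here $q=e^{-2\pi\sqrt{n+3/4}}\le e^{-\pi\sqrt3}<0.005$. Hence
$$1>\prod_{j\ge1}(1+q^{2j-1})^{-12}\ge\exp\Bigl(-\frac{12q}{1-q^2}\Bigr)>1-13q,$$
which proves the inequalities. They imply
$$e^{\pi\sqrt{2n}}E_{2n,2n}=8\exp\Bigl(-\pi\bigl(\sqrt{2n+3/4}-\sqrt{2n}\bigr)\Bigr)+O\bigl(e^{-2\pi\sqrt{2n}}\bigr).$$
The main term is the stated generating function at $u=n^{-1/2}$, and that function is analytic at $u=0$. ∎

## References

[A] N. I. Achieser, *Theory of Approximation*, Ungar, 1956; Dover, 1992.

[B] A. P. Bulanov, Asymptotics for least deviation of $|x|$ from rational functions, *Mat. Sb.* 76 (1968).

[D] L. Durand, Product formulas and Nicholson-type integrals for Jacobi functions. I, *SIAM J. Math. Anal.* 9 (1978), 76–86.

[DLMF] *NIST Digital Library of Mathematical Functions*.

[EY] A. Eremenko and P. Yuditskii, Uniform approximation of sgn(x) by polynomials and entire functions, arXiv:math/0604324.

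[L] P. Liu, Asymptotic error analysis of Gauss quadrature for nonsmooth functions, arXiv:2509.23532.

[N] D. J. Newman, Rational approximation to $|x|$, *Michigan Math. J.* 11 (1964), 11–14.

[NPVY] F. Nazarov, F. Peherstorfer, A. Volberg and P. Yuditskii, Asymptotics of the best polynomial approximation of $|x|^p$ and of the best Laurent polynomial approximation of sgn(x) on two symmetric intervals, arXiv:0903.3652.

[S1] H. Stahl, Best uniform rational approximation of $|x|$ on $[-1,1]$, *Russian Acad. Sci. Sb. Math.* 76 (1993), 461–487.

[S2] H. Stahl, Best uniform rational approximation of $x^\alpha$ on $[0,1]$, *Acta Math.* 190 (2003), 241–306.

[VRC] R. S. Varga, A. Ruttan and A. J. Carpenter, Numerical results on best uniform rational approximation of $|x|$ on $[-1,1]$, *Mat. Sb.* 182 (1991), 1523–1541; *Math. USSR-Sb.* 74 (1993), 271–290.

[Vy] N. S. Vyacheslavov, On the uniform approximation of $|x|$ by rational functions, *Dokl. Akad. Nauk SSSR* 220 (1975).

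[W] H. Weber, *Lehrbuch der Algebra*, Vol. III, 2nd ed., Vieweg, 1908, Table VI.
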